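# Mean Field Games with state constraints and local congestion: pointwise solutions up to the boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider deterministic Mean Field Games in which the agents are confined to a smooth bounded domain, not necessarily convex, and pay the local congestion cost $m^\theta$. In every dimension, for every $\theta>0$, and with vacuum allowed, we show that at intermediate times the value function is Lipschitz and the density is continuous up to the boundary. Both are smooth wherever the density is positive. As a consequence, the game has a unique equilibrium, and almost no agent touches the boundary before the final time.

## 1 Introduction

Mean Field Games (MFG), introduced by Lasry and Lions [LL] and by Huang, Malhamé and Caines [HMC], describe equilibria of a continuum of rational agents. In the basic model of a crowd, the agents must stay in the closure of a domain $\Omega\subset\mathbb R^n$, and each of them pays for the density at his own position. The value function $u$ and the density $m$ should then solve

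$$
\begin{cases}
-\partial_tu+H(t,x,Du)=m^\theta\\
\partial_tm-\operatorname{div}\big(mH_p(t,x,Du)\big)=0\\
m(0)=m_0,\qquad u(T)=G
\end{cases}
\tag{1.1}
$$

in $(0,T)\times\overline\Omega$, with state constraints at the boundary. The purpose of this paper is to solve (1.1) pointwise, boundary included, in a domain that may contain obstacles.

When $m^\theta$ is replaced by a regularizing function of the measure $m(t)$, constrained games are well understood. Cannarsa and Capuani [CC] constructed equilibria as measures on trajectories. Cannarsa, Capuani and Cardaliaguet [CCC1, CCC2] then proved that $u$ is Lipschitz and semiconcave with a fractional modulus, and deduced that the system holds pointwise on the support of $m$. In that setting, mass may concentrate on $\partial\Omega$. Their arguments need a running cost which is known in advance to be regular in $x$. For a local coupling, it is not even clear that the cost of a single trajectory is well defined.

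For local couplings, weak solutions are given by convex duality [CG] or by monotonicity [GU]. Optimality of individual trajectories is then obtained for a special representative of the cost and within a restricted class of competitors [CMS]. Further regularity is known in the following situations.

- Lions [L] observed that eliminating $m$ gives an elliptic equation for $u$ in $(t,x)$, to which Bernstein's method applies. For couplings which tend to $-\infty$ at $m=0$, this yields smooth solutions on the torus (Muñoz [M1]), in convex domains (Porretta [P]) and on closed manifolds (Bocchi and Porretta [BP]).
- For power couplings the equation degenerates at vacuum. Lavenant and Santambrogio [LS] proved that $m$ is bounded, locally in time, if $H$ is quadratic and $\Omega$ is convex. On the torus, with a terminal cost increasing in $m$, [M1] gives a bounded density, and a Lipschitz value function if the data do not depend on $x$.
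- On the real line, for $H=p^2/2$, a detailed theory is due to Cardaliaguet, Muñoz and Porretta [CMP] and to Muñoz [M2].

To our knowledge, neither the boundedness of $m$ nor the Lipschitz continuity of $u$ was known for (1.1) in a nonconvex domain, even for $H=|p|^2/2$.

Our main result (Theorem 4.1) holds for any smooth bounded domain, any $n\ge1$ and $\theta>0$, any bounded $m_0$ and continuous $G$, and smooth uniformly convex Hamiltonians with natural growth. It states that the constrained game has a unique equilibrium, and that

$$
|\partial_tu|+|Du|^2+m^\theta\le\frac{C}{t(T-t)}\qquad\text{in }(0,T)\times\overline\Omega .
$$

Moreover, $m$ is continuous on $(0,T)\times\overline\Omega$. On $\{m>0\}$, boundary points included, $(u,m)$ is a $C^\infty$ solution of (1.1), and the velocity is tangent to $\partial\Omega$. Almost every agent follows a smooth trajectory which is optimal among all admissible curves and stays in the open set $\Omega$ for $0<t<T$. Thus local congestion removes the singular boundary measure of the nonlocal theory.

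The main difficulty lies at the boundary. Set $f=m^\theta$. For a crowd which turns around an obstacle, the normal derivative of $f$ is of the order of $|Du|^2$, with the wrong sign for the maximum principle. The density may therefore vary in a layer of width $f/|Du|^2$, which is arbitrarily thin near vacuum. We deal with vacuum by putting a large multiple of $\sqrt f$, the analogue of the sound speed, in the Bernstein function. This makes the boundary term unbounded. We compensate for it by a corrector which varies on the scale of the layer and acts only on normal velocities of order $\sqrt f$ (Lemma 3.3). The continuity of $m$ then follows from a De Giorgi argument, in the spirit of the work of DiBenedetto [D], Santambrogio and Vespri [SV], and Colombo and Figalli [CF] on degenerate equations.

Section 2 contains the notation, some classical results, and an elliptic approximation of (1.1). In Section 3 we prove the gradient bound and the compactness of the densities. In Section 4 we apply them to the game. The Appendix proves that the approximating problem is solvable.

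## 2 Preliminaries

Throughout the paper, $T,\theta>0$ are fixed and $\Omega\subset\mathbb R^n$ is a bounded connected open set with $C^\infty$ boundary and outward unit normal $\nu$. We set $Q=(0,T)\times\overline\Omega$. We fix $d\in C^\infty(\overline\Omega)$, positive in $\Omega$ and equal to the distance from $\partial\Omega$ near $\partial\Omega$. We write $D$ and $\operatorname{div}$ for the gradient and divergence in $x$, and $\nabla$ and $\operatorname{Div}$ for those in $z=(t,x)$. We set $\langle p\rangle=(1+|p|^2)^{1/2}$.

We also fix $\zeta\in C^\infty([0,\infty))$ such that

$$\zeta(0)=0,\qquad \zeta'(0)=1,\qquad 0\le\zeta'\le1,\qquad \zeta'=0\ \text{ on }[1,\infty).$$

Then $0\le\zeta\le1$, and $s\le C\zeta(s)$ on $[0,1]$.

### 2.1 Assumptions

We assume that $H\in C^\infty(\mathbb R\times\overline\Omega\times\mathbb R^n)$ and that, for some $\mu\ge1$,

- **(H1)** $\mu^{-1}I\le H_{pp}\le\mu I$;
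- **(H2)** $|\partial^\alpha_{(t,x)}\partial_p^{\alpha'}H|\le\mu\langle p\rangle^{2-|\alpha'|}$ whenever $|\alpha|+|\alpha'|\le3$.

This allows for variable metrics, drifts and potentials. The Lagrangian is $L(t,x,v)=\sup_p\{-p\cdot v-H(t,x,p)\}$. We fix $C_0$ so that $P:=H+C_0$ is at least $1$ and comparable to $\langle p\rangle^2$. By (H1),

$$\ell:=p\cdot H_p-H=L(t,x,-H_p)\ge P/C-C. \tag{2.1}$$

### 2.2 Some classical results

**(E) Elliptic estimates** ([Li]; see also [M1, Section 2.3] and [GT, Chapters 6 and 13]). Consider a smooth solution of a quasilinear equation $a(z,\nabla u):\nabla^2u+b(z,u,\nabla u)=0$, with a condition $B(z,\nabla u)=0$ on a smooth portion of the boundary. Suppose that the coefficients are smooth, and that on bounded sets of their arguments the equation is uniformly elliptic and the boundary condition uniformly oblique. Then a $C^1$ bound for $u$ gives local bounds for all derivatives of $u$, up to that portion of the boundary.

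**(W) Weak Harnack inequality** ([GT, Theorem 8.18]). Let $v\ge0$ satisfy $\operatorname{Div}(\mathbf A\nabla v+b)\le C$ weakly in a ball $B_{4R}$, $R\le1$, where $\mathbf A$ and $b$ are bounded and $\mathbf A$ is uniformly elliptic. Then the mean of $v$ on $B_{2R}$ is at most $C'(\inf_{B_R}v+R)$.

**(R) Representation formula** ([S], [CL]). A *constrained viscosity solution* is a subsolution for $x\in\Omega$ and a supersolution for $x\in\overline\Omega$. Let $F$ be continuous and let $u$ be a Lipschitz constrained viscosity solution of $-\partial_tu+H(t,x,Du)=F$ on $[t_1,t_2]\times\overline\Omega$. Then $u(t,x)$ is the minimum of

$$\int_t^{t_2}\big[L(s,\gamma,\dot\gamma)+F(s,\gamma)\big]ds+u(t_2,\gamma(t_2))$$

over the $H^1$ curves in $\overline\Omega$ with $\gamma(t)=x$.

**(S) Superposition principle** ([AGS, Theorem 8.2.1]). Let a narrowly continuous curve of probability measures solve $\partial_tm+\operatorname{div}(mv)=0$ in $(0,T)\times\mathbb R^n$, with $\iint|v|^2dm\,dt<\infty$. Then the measures $m(t)$ are the time marginals of a probability measure on the $H^1$ solutions of $\dot\gamma=v(t,\gamma)$.

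### 2.3 An elliptic approximation

Fix a smooth nonincreasing function $\vartheta$, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. For $0<\varepsilon\le1$ and $s\in\mathbb R$, define

$$
c=(s^2+\varepsilon^2)^{1/4},\quad S=\frac{s+c^2}2,\quad \chi=\theta S,\quad
\mathfrak m=S^{1/\theta}e^{-\varepsilon^2/(8\theta S^2)},\quad \sigma=\frac{s^2}{\varepsilon}\,\vartheta\Big(\frac s\varepsilon\Big).
$$

Since $S'=S/c^2$ and $s=S-\varepsilon^2/(4S)$, one has

$$
\mathfrak m'=\frac{\mathfrak m}\chi,\qquad \chi'=\frac{\chi}{c^2},\qquad 0<\chi\le\theta c^2,\qquad \sigma'\le0\le\sigma,\qquad
s_+^{1/\theta}\le\mathfrak m\le(s_++\varepsilon)^{1/\theta}. \tag{2.2}
$$

These functions are homogeneous in $(s,\varepsilon)$, and $\mathfrak m$ has Gaussian decay as $s/\varepsilon\to-\infty$. Hence

$$\mathfrak m'\sigma\le C\varepsilon^{1/\theta},\qquad \mathfrak m'\sigma\le C\sqrt{\mathfrak m}. \tag{2.3}$$

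To a smooth function $u$ we associate

$$p=Du,\qquad f=f[u]=H(t,x,p)-u_t,\qquad V=H_p(t,x,p),\qquad \mathcal D=\partial_t-V\cdot D.$$

The functions $c,\chi,\sigma$ are always evaluated at $f$. The approximating problem is

$$
\mathcal E[u]:=\mathcal Df-\chi\operatorname{div}V-\sigma=r(t,x,u),\qquad V\cdot\nu=0\ \text{ on }\partial\Omega. \tag{2.4}
$$

The term $r$ is needed only in the Appendix. The principal part of $-\mathcal E$ is

$$u_{tt}-2V\cdot Du_t+(V\otimes V+\chi H_{pp}):D^2u,$$

so (2.4) is elliptic, and its boundary condition is oblique. If $r=0$, then $m=\mathfrak m(f)$ satisfies

$$m_t-\operatorname{div}(mV)=q:=\mathfrak m'(f)\sigma(f). \tag{2.5}$$

Thus (2.4) is Lions' equation for a regularized coupling, with a small creation of mass where $f<0$. The latter will force the limit to be a supersolution in the vacuum.

We call $h\in C^\infty(\overline\Omega)$ an *upper function* if $H_p(t,x,Dh)\cdot\nu>0$ on $\mathbb R\times\partial\Omega$, and a *lower function* if the opposite strict inequality holds. Both classes are dense in $C(\overline\Omega)$: add $\mp s\alpha\zeta(d/\alpha)$ to a smooth function, with $s$ large and then $\alpha$ small. For $y=y(t)$,

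$$\mathcal E[h+y]=-y''-\sigma\big(H(t,x,Dh)-y'\big)+O\big(1+(y')_-\big), \tag{2.6}$$

where the remainder depends on $h$ but not on $\varepsilon$.

**Lemma 2.1.** *Let $u$ solve (2.4), with $r$ nonincreasing in $u$. Let $v=h+y(t)$, where $h$ is an upper function and $\mathcal E[v]>r(t,x,v)$. Then $u-v$ has no positive local maximum at an interior time. The symmetric statement holds for lower functions.*

*Proof.* At a maximum point on $\partial\Omega$ we would have $Du=Dh+s\nu$ with $s\ge0$, so that $V\cdot\nu>0$. At a positive maximum point in $\Omega$ we would have $\mathcal E[u]\ge\mathcal E[v]>r(t,x,v)\ge r(t,x,u)$. ∎

## 3 Gradient bounds and continuity of the density

The two theorems of this section give estimates up to the boundary which are uniform in $\varepsilon$ when $r=0$.

**Theorem 3.1.** *For every $A\ge1$ there exist $C,\varepsilon_0>0$, depending only on $A,\Omega,\mu,\theta$, with the following property. Let $\varepsilon\le\varepsilon_0$, let $I$ be a compact interval, and let $u\in C^\infty(I\times\overline\Omega)$ solve (2.4) with $|u|\le A$. Let $r_0$ be the $C^1$ norm of $r$ on $I\times\overline\Omega\times[-A,A]$. Then*

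$$|u_t|+|Du|^2\le\frac{C(1+|I|)(1+r_0^2/\varepsilon)}{\operatorname{dist}(t,\partial I)}.$$

**Theorem 3.2.** *Let $u_j\in C^\infty([0,T]\times\overline\Omega)$ be uniformly bounded solutions of (2.4), with $r=0$ and $\varepsilon=\varepsilon_j\to0$. Set $f_j=f[u_j]$ and $m_j=\mathfrak m(f_j)$. Then, along a subsequence, $u_j\to u$, $m_j\to m$ and $(f_j)_+\to m^\theta$ locally uniformly in $Q$. Moreover, $u_j\to u$ in $C^\infty_{\rm loc}$ on the relatively open subset $\{m>0\}$ of $Q$.*

Theorem 3.1 also gives the following existence result, which is proved in the Appendix.

**Proposition 3.1.** *For every $A_0$ there exist $A,\varepsilon_0>0$ with the following property. Let $g_0,g_T\in C(\overline\Omega)$ be bounded by $A_0$, let $\varepsilon\le\varepsilon_0$ and let $\delta>0$. Then (2.4) with $r=0$ has a solution $u\in C^\infty([0,T]\times\overline\Omega)$ such that $|u|\le A$, $|u(0)-g_0|\le\delta$ and $|u(T)-g_T|\le\delta$.*

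### 3.1 Proof of Theorem 3.1

We need three lemmas. Define

$$
\mathcal Lw=\mathcal D^2w+\chi\operatorname{div}(H_{pp}Dw)+H_{pp}Df\cdot Dw,\qquad
[w,\tilde w]=\mathcal Dw\,\mathcal D\tilde w+\chi H_{pp}Dw\cdot D\tilde w,
$$

and set $\|w\|=[w,w]^{1/2}$, a pointwise quantity. At an interior maximum point of $w$ one has $\mathcal Lw\le0$. The chain rule reads

$$\mathcal L\,F(Y_1,\dots,Y_k)=\sum_iF_i\,\mathcal LY_i+\sum_{i,j}F_{ij}[Y_i,Y_j]. \tag{3.1}$$

Below, $\partial_i$ is any of $\partial_t,\partial_{x_1},\dots,\partial_{x_n}$, and $H_i$ is the corresponding partial derivative of $H$ at fixed $p$. Derivatives of $r$ are total derivatives.

**Lemma 3.1.** *Let $\beta=\chi'\operatorname{div}V+\sigma'$ and $U=H_{pp}H_x+H_{pt}-H_{px}V$. Then*

$$\mathcal D\partial_iu=H_i-\partial_if,\qquad \mathcal Du=-(\ell+f),\qquad \mathcal DV=U-H_{pp}Df, \tag{3.2}$$

$$\mathcal Lf=\beta\,\mathcal Df+H_{pp}Df\cdot Df+\chi\operatorname{tr}\big((DV)^2\big)+\chi\operatorname{div}U+\mathcal Dr, \tag{3.3}$$

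$$\mathcal L\partial_iu=-\beta\,\partial_if+\mathcal DH_i-\chi\operatorname{div}H_{pi}-H_{pi}\cdot Df-\partial_ir. \tag{3.4}$$

*On $\partial\Omega$ one has*

$$|H_{pp}\nu\cdot Df|\le C\langle p\rangle^2,\qquad |H_{pp}\nu\cdot Du_t|\le C\langle p\rangle. \tag{3.5}$$

*Proof.* The identities (3.2) follow from the definition of $f$. To get (3.3), apply $\mathcal D$ to (2.4) and use

$$\mathcal D\operatorname{div}V=\operatorname{div}\mathcal DV+\operatorname{tr}\big((DV)^2\big).$$

To get (3.4), apply $\mathcal D$ to the first identity in (3.2) and use

$$\mathcal D\partial_if=\partial_i\mathcal Df+\partial_iV\cdot Df=\beta\,\partial_if+\chi\operatorname{div}\partial_iV+\partial_ir+\partial_iV\cdot Df,$$

where $\partial_iV=H_{pp}D\partial_iu+H_{pi}$. Finally, $\mathcal D$ and $\partial_t$ are tangent to the boundary. Applying them to the relation $V\cdot Dd=0$ gives (3.5). ∎

Set $\rho=(P+c^2)^{1/2}$, so that $\rho^2$ is comparable to $1+|u_t|+|Du|^2$. Let $(t_0,x_0)$ maximize $\rho^2\operatorname{dist}(t,\partial I)$, and put $M=\rho(t_0,x_0)$ and $s_0=\operatorname{dist}(t_0,\partial I)$. It suffices to rule out the inequality

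$$M^2s_0\ge2\Lambda+|I|(\Lambda^2+r_0^2/\varepsilon)$$

for a large constant $\Lambda$. Suppose that it holds. Since $\rho\le2M$ for $|t-t_0|\le s_0/2$, we have

$$M\ge\Lambda,\qquad r_0\le\sqrt\varepsilon\,M,\qquad \rho\le2M\ \text{ on }J\times\overline\Omega,\quad J:=\{|t-t_0|\le\Lambda/M^2\}\subset I. \tag{3.6}$$

We shall choose parameters $\lambda_0\ge1$, $K\ge1$, $\lambda\ge2$, $\delta\in(0,1/90)$, $\varepsilon_0$ and $\Lambda\ge5$, in this order. The constants $C$ do not depend on them until we say otherwise. The constants $C_*$ may depend on the first four. No constant depends on $M$, $\varepsilon$ or $\Lambda$.

On $J\times\overline\Omega$ we define

$$
\omega=KM\Big(\delta+\frac\lambda c\Big),\qquad E_0=c\rho\,\omega=KM\rho(\delta c+\lambda),
$$

$$
E^2=E_0^2+|Df|^2+\chi|D^2u|^2+\frac{(\mathcal Df)^2}{c^2}.
$$

We shall use without comment the inequalities

$$c\le\rho,\quad \langle p\rangle\le C\rho,\quad 1\le\rho^2\le2M\rho\le2E_0,$$

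$$|r|\le cM,\quad |Dr|\le CE_0,\quad |\partial_tr|+|\mathcal Dr|\le C\rho E_0 .$$

The coefficient $\beta$ may be very large, and a part of it has to be treated by its sign. We regard each quantity $Y$ below as a function of the variables $(t,x,u,p,f)$; in particular, $u_t=H-f$. By (3.2),

$$\mathcal DY=\{Y\}+Y_f\,\mathcal Df-Y_p\cdot Df,\qquad \{Y\}:=Y_t-V\cdot Y_x-(\ell+f)Y_u+H_x\cdot Y_p .$$

At a given point, take any decomposition $\beta=\beta_0+\beta_1$ with $|\beta_1|\le2E/c$, and set

$$\mathcal L_0Y=\mathcal LY-\beta_0\big(\mathcal DY-\{Y\}\big).$$

The operator $\mathcal L_0$ also satisfies (3.1). Note that $\mathcal L_0t=0$ and $\|t\|=1$.

**Lemma 3.2.** *The following estimates hold.*

1. $\|p\|\le CE$ *and* $|\mathcal L_0p|\le CE^2/c$.
2. $\|u_t\|\le C\rho E$ *and* $|\mathcal L_0u_t|\le C(1+|\beta_1|)\rho E$.
3. $\|f\|\le CcE$, $|\mathcal L_0f|\le CE^2$, *and*
$$\mathcal L_0f\ge\beta_1\mathcal Df+C^{-1}\big(|Df|^2+\chi|D^2u|^2\big)-CE_0E .$$
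4. $\|x\|\le C\rho$, $|\mathcal L_0x|\le C\rho E/\langle p\rangle$ *and* $|\mathcal L_0u|\le C\rho E$.

*Proof.* The bounds on $\|\cdot\|$ follow from (3.2) and from

$$f_t=\mathcal Df+V\cdot Df=O(\rho E),\qquad Du_t=H_x+D^2u\,V-Df.$$

By (3.4) and (H2), $\mathcal L_0\partial_iu=-\beta_1\partial_if+O(\rho E)$. This gives (1) and (2).

For (3), use (3.3), where $DV=H_{pp}D^2u+O(\rho)$, together with

$$\operatorname{tr}\big((H_{pp}D^2u)^2\big)\ge\mu^{-2}|D^2u|^2,\qquad |\operatorname{div}U|\le C\big(\rho^2+\rho|D^2u|\big).$$

Finally, $\mathcal L_0=\mathcal L$ on $x$ and on $u$. Since $|H_{ppp}|\le C/\langle p\rangle$, we have

$$|\mathcal Lx|\le C\big(\rho^2+|Df|+\chi|D^2u|/\langle p\rangle\big),$$

$$\mathcal Lu=-\mathcal D\ell-\mathcal Df+\chi\operatorname{div}(H_{pp}p)+H_{pp}Df\cdot p=O(\rho E).$$

This gives (4). ∎

We now introduce the boundary corrector

$$Z=c\,\zeta(y)\,\zeta'\Big(\frac{N^2}{c^2}\Big),\qquad\text{where}\quad N=V\cdot Dd,\quad y=\langle p\rangle B,\quad B=\frac{\zeta(\omega d)}c .$$

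Its slope at the boundary is as large as we wish, while the constants in the next lemma do not depend on $K,\lambda,\delta$.

**Lemma 3.3.** *One has $0\le Z\le c$, and $DZ=-\langle p\rangle\omega\,\nu$ on $\partial\Omega$. Moreover,*

$$\|Z\|\le CE,\qquad \mathcal L_0Z\ge-CE^2/c,\qquad |\{Z\}|\le CE_0 .$$

*Proof.* The first two assertions are immediate, since $d=N=0$ on $\partial\Omega$. Where $|N|\ge c$, the function $Z$ vanishes with all its derivatives. So we assume $|N|\le c$.

Let us say that $Y$ has *order* $s$ if $\|Y\|\le CsE/c$ and $|\mathcal L_0Y|\le CsE^2/c^2$. By (3.1), orders multiply for quantities which are bounded by a multiple of their order. Likewise, a smooth function of a bounded quantity of order $1$ has order $1$. By Lemma 3.2, $f$ has order $c^2$. Since $|c'|\le C/c$ and $|c''|\le C/c^3$, each power $c^k$ has order $c^k$, and $\omega$ has order $\omega$.

*Step 1: the velocity cutoff.* By (H2), (3.1) and Lemma 3.2,

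$$\|N\|\le CE,\qquad |\mathcal L_0N|\le CE^2\big(c^{-1}+\langle p\rangle^{-1}\big).$$

As $|N|\le\min\{c,C\langle p\rangle\}$, the function $N^2$ has order $c^2$. Hence $c\,\zeta'(N^2/c^2)$ has order $c$.

*Step 2: the factor $B$.* Since $\mathcal Dd=-N$, we have $\|d\|\le Cc$. This is the purpose of the velocity cutoff. We also have $|\mathcal L_0d|\le C\rho E/\langle p\rangle$. Using $c\rho\omega\le E$, we find for $X=\omega d$ that

$$\|X\|\le C\Big(\frac{XE}c+\frac E\rho\Big),\qquad |\mathcal L_0X|\le C\Big(\frac{XE^2}{c^2}+\frac{E^2}{c\langle p\rangle}\Big).$$

The same bounds hold with $\zeta(X)$ in place of $X$ on both sides, because $X\le C\zeta(X)$ for $X\le1$ and $\zeta$ is constant for $X\ge1$. Therefore

$$\|B\|\le C\Big(B+\frac1\rho\Big)\frac Ec,\qquad |\mathcal L_0B|\le C\Big(B+\frac1{\langle p\rangle}\Big)\frac{E^2}{c^2}.$$

*Step 3: the factor $\zeta(y)$.* Where $y\le1$, we have $B\le\min\{\langle p\rangle^{-1},c^{-1}\}\le C/\rho$. Since $\langle p\rangle$ is convex in $p$, (3.1) gives $\mathcal L_0\langle p\rangle\ge-CE^2/c$. It follows that

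$$\|y\|\le CE/c,\qquad \mathcal L_0y\ge-CE^2/c^2 .$$

As $\zeta'\ge0$, the function $\zeta(y)$ satisfies these two bounds, also where $y\ge1$. Together with Step 1, they give the estimates of $\|Z\|$ and $\mathcal L_0Z$.

*Step 4.* We have $\{c\}=\{\omega\}=0$, $\{d\}=-N$, and $|\{N\}|+|\{\langle p\rangle\}|\le C\rho^2$. Hence $|\{B\}|\le\omega$ and $|\{Z\}|\le C(\rho^2+c\rho\omega)\le CE_0$. ∎

*Proof of Theorem 3.1.* Let $\Psi(f)=\int_0^fds/c(s)$. This function has the sign of $f$, and

$$\frac{|f|}c\le|\Psi|\le2\sqrt{|f|}\le2c,\qquad c\,\mathcal L_0\Psi=\mathcal L_0f-\frac f{2c^4}\|f\|^2. \tag{3.7}$$

*Step 1: the Bernstein functions.* Suppose that $f\le-1$ and take $\beta_1=0$. Then $-f/(2c^4)\ge1/(4c^2)$, so Lemma 3.2 gives $c\,\mathcal L_0\Psi\ge E^2/C-CE_0^2$. By Lemma 3.3 we can fix $\lambda_0$, independently of the other parameters, so that

$$c\,\mathcal L_0(Z+\lambda_0\Psi)\ge E^2-C_*E_0^2\qquad\text{if } f\le-1 \text{ and }\beta_1=0. \tag{3.8}$$

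Put $\tau=1/(100\lambda_0)$. Recalling that $P-f=u_t+C_0$, we define

$$W_1=\frac{P-f}M+Z+\lambda\Psi,\qquad W_2=\frac{P-f}{2M}+\tau(Z+\lambda_0\Psi).$$

On $J\times\overline\Omega$ we have $|\tau(Z+\lambda_0\Psi)|\le0.06M$ and $|W_i|\le5\lambda\rho\le10\lambda M$.

At $(t_0,x_0)$ we have $P+|f|\ge M^2-1$ and $c\le M$. If $f\ge0$ there, then $W_1\ge(P+f)/M$. If $f<0$, then $W_2\ge(P+|f|)/(2M)-0.06M$. In either case $\max\{W_1,W_2\}\ge0.4M$ at this point. Now set

$$w_i=W_i+M\varphi(u)-\psi(t),\qquad \varphi(u)=\delta\Big(2-\frac uA\Big)^2,\qquad \psi(t)=\frac{11\lambda M^5(t-t_0)^2}{\Lambda^2}.$$

Here $0\le\varphi\le0.1$, while $-\varphi'$ and $\varphi''$ are comparable to $\delta$. Both $w_i$ are negative at the ends of $J$. Hence $\max\{w_1,w_2\}$ attains its maximum over $J\times\overline\Omega$ at a point $\bar z$ whose time is interior to $J$. At $\bar z$,

$$\max\{W_1,W_2\}\ge0.3M,\quad \frac M{20\lambda}\le\rho\le2M,\quad |\psi'|\le\frac{C_*M\rho^2}\Lambda,\quad \psi''\le\frac{C_*M\rho^4}{\Lambda^2}. \tag{3.9}$$

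*Step 2: $\bar z$ is not on the boundary.* By (3.5) and Lemma 3.3, on $\partial\Omega$ we have

$$H_{pp}\nu\cdot Dw_i\le-\frac\tau\mu\langle p\rangle\omega+C\langle p\rangle\Big(\frac1M+\frac{\lambda\langle p\rangle}c+\delta M\Big)\le\langle p\rangle\omega\Big(-\frac\tau\mu+\frac CK\Big).$$

We fix $K$ so that this is negative. Since $H_{pp}\nu$ points outward, $\bar z$ is an interior point. From now on $C$ may depend on $\lambda_0$ and $K$, and all quantities are evaluated at $\bar z$. If $w_i$ realizes the maximum, then

$$\nabla w_i=0,\qquad \mathcal L_0w_i\le\beta_0\{w_i\}. \tag{3.10}$$

*Step 3: the case $W_1\ge W_2$.* If $f<0$, the inequality $W_1>0$ gives $\lambda|f|/c\le3\rho$. Therefore, for $\Lambda$ large,

$$|f|\le3\rho^2/\lambda\quad\text{and}\quad c\le2\rho/\sqrt\lambda\qquad\text{if }f<0. \tag{3.11}$$

By (2.1), whatever the sign of $f$, we get $\ell+f\ge\rho^2/C$ once $\lambda$ and then $\Lambda$ are large.

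By (2.2) and (2.4), $\beta=\beta_0+\beta_1$ with

$$\beta_0=\sigma'-\frac\sigma{c^2}\le0,\qquad \beta_1=\frac{\mathcal Df-r}{c^2},\qquad|\beta_1|\le\frac{2E}c .$$

If $f\ge0$, then $\beta_0=0$. If $f<0$, then Lemma 3.3, (3.9) and (3.11) give

$$\{w_1\}\ge\frac{\delta M\rho^2}C-CE_0-|\psi'|\ge M\rho^2\Big(\frac\delta C-\frac{C\delta}{\sqrt\lambda}-\frac{C_*}\Lambda\Big)\ge0 .$$

In both cases, (3.10) yields $\mathcal L_0w_1\le0$.

The relation $\nabla w_1=0$ reads

$$\frac\lambda c\nabla f=-\nabla\Big(\frac{u_t}M+Z\Big)-M\varphi'\nabla u+\nabla\psi .$$

We have $\|u_t/M+Z\|\le CE$. Taking the space components, and then the component along $\mathcal D$, we obtain

$$\frac{\lambda\sqrt\chi\,|Df|}c\le CE,\qquad \frac{\delta M\rho^2}C\le C\lambda E+|\psi'|. \tag{3.12}$$

Next, $\beta_1\mathcal Df\ge(\mathcal Df)^2/c^2-E_0E$. Hence (3.7), Lemma 3.2 and the first inequality in (3.12) give

$$c\,\mathcal L_0\Psi\ge\frac{(\mathcal Df)^2}{2c^2}+\frac{|Df|^2+\chi|D^2u|^2}C-CE_0E-\frac{CE^2}{\lambda^2}\ge\frac{E^2}C-CE_0^2$$

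for $\lambda$ large. Moreover, by Lemmas 3.2 and 3.3, and since $\delta M\rho\le E/c$,

$$\mathcal L_0\Big(\frac{u_t}M+Z\Big)\ge-\frac{CE^2}c,\qquad
M\mathcal L_0\varphi(u)\ge M\varphi''(\ell+f)^2-C\delta M\rho E\ge\frac{\delta M\rho^4}C-\frac{CE^2}c .$$

None of the conditions imposed on $\lambda$ involves $\delta$. We fix $\lambda$ large enough to absorb also the terms $CE^2/c$, and find

$$0\ge\mathcal L_0w_1\ge\frac{\lambda E^2}{Cc}-\frac{C\lambda E_0^2}c+\frac{\delta M\rho^4}C-\psi'' .$$

By (3.9),

$$\frac{\lambda E_0^2}c\le C\lambda^2\delta^2M\rho^4+\frac{C\lambda^3M^2\rho^2}c .$$

Fix $\delta$ so small that the contribution of the first term on the right is absorbed by half of $\delta M\rho^4/C$. For $\Lambda$ large, the other half absorbs $\psi''$. We are left with $E\le C\lambda M\rho$. The second inequality in (3.12) then gives

$$\delta\le C_*\big(\rho^{-1}+\Lambda^{-1}\big)\le C_*/\Lambda,$$

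which is false for $\Lambda$ large.

*Step 4: the case $W_2>W_1$.* By (3.9), $(P-f)/(2M)\ge0.24M$, so that

$$0>W_1-W_2\ge0.18M+\lambda\Psi .$$

Hence $f\le-M^2/C_*\le-1$. In particular, $M/C_*\le c\le2M$ and $\sigma=f^2/\varepsilon$. Also, $E_0\le C_*M^3$.

Equation (2.4) gives $\sigma\le CcE$, and so

$$|\beta|\le\frac{\chi|\operatorname{div}V|}{c^2}+\frac{2\sigma}{|f|}\le\frac{CE}c .$$

We take $\beta_0=\beta$ and $\beta_1=0$. Since $|\{w_2\}|\le C_*M^3$, we deduce from (3.10), (3.8) and Lemma 3.2 that

$$C_*M^2E\ge\mathcal L_0w_2\ge\frac{\tau E^2}{2M}-C_*\big(M^2E+M^5\big).$$

Thus $E\le C_*M^3$, and

$$\frac{M^4}{C_*\varepsilon}\le\sigma\le CcE\le C_*M^4 .$$

This is false if $\varepsilon_0$ is small. Hence (3.6) is impossible, and the theorem is proved. ∎

### 3.2 Proof of Theorem 3.2

By Theorem 3.1, the gradients $\nabla u_j$ are uniformly bounded on compact subsets of $Q$. Constants may now depend on such a subset, and we often omit the index $j$. Set

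$$\mathbf A=\frac m\chi\,(1,-V)\otimes(1,-V)+m\begin{pmatrix}0&0\\0&H_{pp}\end{pmatrix}.$$

Where $f>0$ we have $\sigma=0$, and (2.5) gives $\operatorname{Div}(\mathbf A\nabla f)=\frac m\chi(\mathcal Lf-\beta\mathcal Df)$. So, by (3.3) and (3.5), on $\{f>0\}$ we have

$$
\operatorname{Div}(\mathbf A\nabla f)\ge\frac mC\big(|D^2u|^2+|Df|^2\big)-Cm,\qquad
|\mathbf A\nabla f\cdot(0,\nu)|\le Cm\ \text{ on }\partial\Omega. \tag{3.13}
$$

On the same set, (3.2) and the equation $\mathcal Df=\chi\operatorname{div}V$ show that $|\nabla^2u|\le C(1+|D^2u|+|Df|)$.

**Lemma 3.4.** *Suppose that $z_j\to z_0\in Q$ and $\liminf f_j(z_j)>0$. Then, along a subsequence, the functions $f_j$ are bounded below by a positive constant on a fixed neighborhood of $z_0$ in $Q$.*

*Proof.* If $z_0$ is a boundary point, we flatten the boundary by a rotation followed by a map $(x',x_n)\mapsto(x',x_n-h(x'))$. The Jacobian is $1$, so (2.4) keeps its form, with a new Hamiltonian which satisfies (H1) and (H2) locally. The boundary condition becomes $V^n=0$ on $\{x_n=0\}$.

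Let $B_R$ be the ball, or the half ball, of center $z_0$ and radius $R$. We write $(g)_R$ for the mean of $g$ on $B_R$. Along a subsequence, $b_j(R)=\sup_{B_R}f_j$ converges for all small dyadic $R$. As $R\to0$, the limits decrease to some $b>0$. Constants may depend on $b$, and $o(1)$ denotes a quantity for which $\lim_{R\to0}\limsup_{j\to\infty}|o(1)|=0$.

*Step 1: $f$ is close to $b$ in the mean.* On $\{f\ge b/2\}$ the matrix $\mathbf A$ is bounded and uniformly elliptic. Elsewhere we replace it by the identity. By (3.13), the function $v=\min\{b_j(4R)-f,\,b/4\}\ge0$ satisfies

$$\int\mathbf A\nabla v\cdot\nabla\phi\ge-C\int\phi-C\int_{\{x_n=0\}}\phi$$

for nonnegative test functions $\phi$ in $B_{4R}$, which need not vanish on the flat boundary. The last integral occurs only in the boundary case, and it equals $-\int\partial_{x_n}\phi$. After even reflection, (W) gives

$$(v)_{2R}\le C\big(b_j(4R)-b_j(R)+R\big)=o(1).$$

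Since $f$ is bounded, $(|f-b|)_R=o(1)$.

*Step 2: $\nabla u$ is close to a constant in the mean.* Fix $\alpha\in(0,b/2)$. For $R$ small and $j$ large, $f\le b+\alpha$ on $B_{2R}$. We test (3.13) with $(f-b+\alpha)_+\phi^2$, where $\phi$ is a cutoff between $B_R$ and $B_{2R}$. This yields

$$\int_{B_R}(f-b+\alpha)_+|\nabla^2u|^2\le C\big(\alpha^2R^{n-1}+\alpha R^n\big),$$

and therefore

$$R^2\big(|\nabla^2u|^2\,\mathbf 1_{\{f>b-\alpha/2\}}\big)_R\le C(\alpha+R).$$

Let $\Theta=\Theta(f)$ be a Lipschitz cutoff, equal to $0$ for $f\le b-\alpha/2$ and to $1$ for $f\ge b-\alpha/4$. By Step 1, the set $\{\Theta\ne1\}$ has relative measure $o(1)$ in $B_R$. The Cauchy–Schwarz inequality then gives $R(|\nabla\Theta|)_R=o(1)$, and so

$$R\big(|\nabla(\Theta\nabla u)|+|\nabla(\Theta V)|\big)_R\le C\sqrt\alpha+o(1).$$

We apply Poincaré's inequality and recall that $\alpha$ is arbitrary. This gives

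$$\big(|\nabla u-(\nabla u)_R|\big)_R=o(1).$$

In the boundary case we also get $(|V^n|)_R=o(1)$, since $\Theta V^n$ vanishes on $\{x_n=0\}$.

Let $V_0=H_p(z_0,(Du)_R)$, with the last component replaced by $0$ in the boundary case. This replacement changes $V_0$ by $o(1)$. Put

$$\xi=(-1,V_0),\qquad w=\partial_\xi u-L(z_0,-V_0).$$

The constant vector $\xi$ is tangent to the boundary. By the definition of $L$ and the estimates above,

$$f\ge w-CR\ \text{ on }B_R,\qquad (|w-b|)_R=o(1). \tag{3.14}$$

*Step 3: an energy inequality for $w$.* Let $\mathcal F=m(-1,V)$. Then $\operatorname{Div}\mathcal F=-q$, and the normal component of $\mathcal F$ vanishes on the boundary. We differentiate along $\xi$ and test with $v^3\phi^2$, where now $v=(\kappa-w)_+$, $0<\kappa<b$, and $0\le\phi\le1$ is a cutoff in $B_R$. We obtain

$$3\int v^2\phi^2\,\partial_\xi\mathcal F\cdot\nabla w=-\int\mathcal F\cdot\partial_\xi\big(v^3\nabla(\phi^2)\big)+\int q\,\partial_\xi(v^3\phi^2).$$

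Let $H_\xi$ be the derivative of $H$ along $\xi$ at fixed $p$. Then $(-1,V)\cdot\nabla w=\partial_\xi f-H_\xi$, so that

$$
\partial_\xi\mathcal F\cdot\nabla w=\frac m\chi(\partial_\xi f)^2-H_\xi\,\partial_\xi m+m\big(H_{pp}Dw+H_{p\xi}\big)\cdot Dw
\ge\frac mC|\nabla w|^2-C-H_\xi\,\partial_\xi m .
$$

We integrate the last term by parts:

$$\int v^2\phi^2H_\xi\,\partial_\xi m=-\int m\,\partial_\xi\big(H_\xi v^2\phi^2\big),\qquad |\partial_\xi(H_\xi)|\le C(1+|\nabla w|).$$

Put $k_\phi=1+\|\nabla\phi\|_\infty+\|\nabla^2\phi\|_\infty^{1/2}$. The functions $m$ and $v$ are bounded, and $q\le C\sqrt m$ by (2.3). So each error term has integrand at most $C(k_\phi\sqrt m\,v\phi|\nabla w|+k_\phi^2)$, and it vanishes outside $\{v>0\}\cap\operatorname{supp}\phi$. Young's inequality gives

$$\int m\,v^2\phi^2|\nabla w|^2\le Ck_\phi^2\,\big|\{w<\kappa\}\cap\operatorname{supp}\phi\big|. \tag{3.15}$$

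*Step 4: iteration.* For $R$ small, (3.14) shows that $f\ge b/4$, and hence $m\ge1/C$, on $B_R\cap\{w\ge b/2\}$. Set

$$\kappa_i=\frac b2+\frac b{2^{i+2}},\qquad R_i=\frac R2+\frac R{2^{i+1}},\qquad Y_i=R^{-n-1}\big|B_{R_i}\cap\{w<\kappa_i\}\big|.$$

Let $\phi$ be a cutoff between $B_{R_{i+1}}$ and $B_{R_i}$, and let

$$g=\phi\,\big(\min\{(\kappa_i-w)_+,\ \kappa_i-\kappa_{i+1}\}\big)^2.$$

By (3.15), $\int|\nabla g|^2\le C4^iR^{n-1}Y_i$. The Sobolev inequality $\int g^2\le C|\{g>0\}|^{2/(n+1)}\int|\nabla g|^2$ then gives

$$Y_{i+1}\le C\,64^i\,Y_i^{1+2/(n+1)}.$$

By (3.14), $Y_0=o(1)$. So, for some fixed small $R$ and all large $j$, we have $Y_i\to0$. Therefore $w\ge b/2$ and $f\ge b/4$ on $B_{R/2}$. ∎

*Proof of Theorem 3.2.* On a neighborhood where $f_j\ge1/C$, equation (2.4) is uniformly elliptic, and its coefficients have $C^k$ bounds independent of $j$. We may modify $\chi$ and $\sigma$ below this level, so (E) gives local $C^k$ bounds for $u_j$ there.

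Suppose that the functions $(f_j)_+$ were not locally equicontinuous. Along a subsequence, there would be points $z_j,z_j'\to z_0\in Q$ with $(f_j)_+(z_j)-(f_j)_+(z_j')\ge\alpha>0$. Lemma 3.4 and the preceding remark would give a uniform $C^1$ bound for $f_j$ near $z_0$, a contradiction. The theorem follows from the Arzelà–Ascoli theorem, (2.2) and (E). ∎

## 4 The Mean Field Game system

In this section, $m_0\in L^\infty(\Omega)$ is a probability density and $G\in C(\overline\Omega)$.

### 4.1 Constrained MFG equilibria and mild solutions

We adapt the definitions of [CC] to a local cost. Let $\Gamma$ be the set of $H^1$ curves $\gamma:[0,T]\to\overline\Omega$, with the uniform distance, and let $e_t(\gamma)=\gamma(t)$. For a Borel function $m\ge0$ on $Q$, we set

$$J_m[\gamma]=\int_0^T\big[L(t,\gamma,\dot\gamma)+m(t,\gamma)^\theta\big]dt+G(\gamma(T)).$$

**Definition 4.1.** A Borel probability measure $\eta$ on $\Gamma$ with $e_0\sharp\eta=m_0\,dx$ is a *constrained MFG equilibrium* if there is a Borel function $m\ge0$ such that:

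- $e_t\sharp\eta=m(t,\cdot)\,dx$ for a.e. $t$, and $\int J_m\,d\eta<\infty$;
- $\eta$-a.e. $\gamma$ minimizes $J_m$ among all curves of $\Gamma$ which start at $\gamma(0)$.

The associated *mild solution* is the pair $(u,m)$, where

$$u(t,x)=\inf_{\gamma\in\Gamma,\ \gamma(t)=x}\Big\{\int_t^T\big[L(s,\gamma,\dot\gamma)+m(s,\gamma)^\theta\big]ds+G(\gamma(T))\Big\}. \tag{4.1}$$

**Theorem 4.1.** *Assume (H1) and (H2). There exists a unique constrained MFG equilibrium $\eta$. The function $m$ in Definition 4.1 can be taken continuous on $Q=(0,T)\times\overline\Omega$, and the associated mild solution has the following properties.*

*(i) The function $u$ is bounded and continuous on $(0,T]\times\overline\Omega$ and locally Lipschitz in $Q$. Moreover,*

$$|u_t|+|Du|^2+m^\theta\le\frac C{t(T-t)}\quad\text{a.e. in }Q,$$

*where $C$ depends only on $\Omega,T,\mu,\theta,\|m_0\|_\infty$ and $\|G\|_\infty$.*

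*(ii) The function $u$ is a constrained viscosity solution of $-u_t+H(t,x,Du)=m^\theta$ in $Q$, and $u(T)=G$.*

*(iii) On $Q_m=\{z\in Q:m(z)>0\}$, both $u$ and $m$ are $C^\infty$ and the two equations in (1.1) hold pointwise. At the points of $Q_m$ with $x\in\partial\Omega$, one has $H_p(t,x,Du)\cdot\nu=0$.*

*(iv) The flux $mH_p(t,x,Du)$, extended by zero, is continuous on $Q$. The continuity equation holds against all test functions in $C^1_c(Q)$, and $m(t)\to m_0$ narrowly as $t\to0$.*

*(v) For $\eta$-a.e. $\gamma$ and for all $t\in(0,T)$,*

$$\gamma(t)\in\Omega,\qquad m(t,\gamma(t))>0,\qquad\dot\gamma(t)=-H_p\big(t,\gamma(t),Du(t,\gamma(t))\big).$$

**Remark 4.1.** In [CCC2], the space derivative of $u$ at a boundary point of the support of $m$ is defined by selecting, in the superdifferential, the element for which the velocity is tangential. By (iii), here that element is the classical gradient wherever $m>0$.

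**Remark 4.2.** We have $\int J_m\,d\eta\le\int J_m\,d\eta'$ for every $\eta'$ with the same initial law. By convexity, $\eta$ minimizes the potential

$$\int\Big(\int_0^TL\,dt+G(\gamma(T))\Big)d\eta'+\frac1{1+\theta}\iint(m')^{1+\theta},$$

where $m'$ is the density of $\eta'$. The optimal density is unique by strict convexity. So Theorem 4.1 is also a regularity theorem for the variational solutions.

**Remark 4.3.** The total mass plays no role in the estimates. Replacing $m$ by $\kappa^{1/\theta}m$, we see that the theorem holds for the coupling $\kappa m^\theta$. The bound on $|u_t|+|Du|^2+\kappa m^\theta$ is then uniform in $\kappa\in(0,1]$.

The proof occupies the rest of this section.

### 4.2 Construction of the solution

To choose the initial values of the approximations, we use the dual problem of the variational theory [CG]. Let $\Phi(s)=\int_0^{s_+}a^{1/\theta}da$. Let $\mathcal K$ be the set of Lipschitz functions $\phi$ on $[0,T]\times\overline\Omega$ with $\phi(T)\le G$, and consider the convex functional

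$$\mathcal J(\phi)=\iint\Phi(f[\phi])-\int\phi(0)\,m_0 .$$

**Lemma 4.1.** *There exist uniformly bounded solutions $u_j\in C^\infty([0,T]\times\overline\Omega)$ of (2.4), with $r=0$ and $\varepsilon_j\to0$, such that $|u_j(T)-G|\le1/j$ and $\mathcal J(u_j)\to\inf_{\mathcal K}\mathcal J\in\mathbb R$. The uniform bound depends only on the quantities listed in Theorem 4.1(i).*

*Proof. Step 1: a bounded minimizing sequence.* Fix an upper function $h$ and set

$$v=h+B(1+e^{\kappa T}-e^{\kappa t}),\qquad \bar m=f[v]^{1/\theta},\qquad \bar V=H_p(t,x,Dh).$$

For $\kappa$ and then $B$ large, we have $f[v]>0$, $\bar m_t-\operatorname{div}(\bar m\bar V)\ge0$, $\bar m(0)\ge m_0$ and $v(T)\ge G$. Given $\phi\in\mathcal K$, put $g=(\phi-v)_+$, so that $g(T)=0$. By convexity and integration by parts,

$$\mathcal J(\phi)-\mathcal J(\min\{\phi,v\})\ge\iint\bar m\,(-g_t+\bar V\cdot Dg)-\int g(0)\,m_0\ge0 .$$

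The function $\underline v=\min G-\mu(T-t)$ satisfies $f[\underline v]\le0$, so taking the maximum with $\underline v$ does not increase $\mathcal J$ either. Hence the infimum is finite, and there is a uniformly bounded minimizing sequence $\phi_j$.

*Step 2: replacement by solutions.* Let $\Phi_\varepsilon(s)=\int_{-\infty}^s\mathfrak m$. Then $\Phi\le\Phi_\varepsilon$, and $\Phi_\varepsilon\to\Phi$ locally uniformly. Choose $\varepsilon_j\to0$ such that

$$\iint\Phi_{\varepsilon_j}(f[\phi_j])\le\iint\Phi(f[\phi_j])+\frac1j .$$

Proposition 3.1 gives uniformly bounded solutions $u_j$ with $|u_j(0)-\phi_j(0)|\le1/j$ and $|u_j(T)-G|\le1/j$. By (2.5), for every Lipschitz function $\phi$,

$$\int_{t_1}^{t_2}\!\!\int m_j(-\phi_t+V_j\cdot D\phi)=\int(m_j\phi)(t_1)-\int(m_j\phi)(t_2)+\int_{t_1}^{t_2}\!\!\int q_j\phi, \tag{4.2}$$

where $q_j\to0$ uniformly by (2.3).

Set $I_j=\iint\Phi(f_j)$. Taking $\phi=1$ in (4.2) and using (2.2), we get $\sup_t\int m_j(t)\le C(1+I_j)$. Now apply convexity and (4.2) with $\phi=u_j-\phi_j$. Since $\phi(0)\le1/j$ and $\phi(T)\ge-1/j$, we find

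$$I_j-\iint\Phi_{\varepsilon_j}(f[\phi_j])\le\iint m_j(-\phi_t+V_j\cdot D\phi)\le o(1)(1+I_j).$$

Hence $\mathcal J(u_j)\le\mathcal J(\phi_j)+o(1)$. As $u_j-1/j\in\mathcal K$, the conclusion follows. ∎

Let $(u,m)$ be a limit of this sequence given by Theorem 3.2. Then $m$ is continuous, and Theorem 3.1 gives the estimate in (i). Property (iii) follows from the smooth convergence on $Q_m$. We set $V=H_p(t,x,Du)$ on $Q_m$ and $V=0$ elsewhere.

### 4.3 The Hamilton–Jacobi–Bellman equation

**Proposition 4.1.** *The function $u$ is a constrained viscosity solution of $-u_t+H(t,x,Du)=m^\theta$ in $Q$. It converges uniformly to $G$ as $t\to T$, and it satisfies (4.1) for $t>0$.*

*Proof. Step 1: the equation.* Since $f_j\le(f_j)_+\to m^\theta$ locally uniformly, $u$ is a subsolution in the interior. For the supersolution property, let $\phi$ be smooth and let $u-\phi$ have a strict local minimum, relative to $Q$, at $z_0$.

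Suppose first that $m(z_0)>0$. Then $\phi_t=u_t$ at $z_0$. If $z_0$ is interior, also $D\phi=Du$, and there is nothing to prove. If $z_0$ is on the boundary, then $D\phi=Du+s\nu$ for some $s\ge0$. Since $H$ is convex and $V\cdot\nu=0$, we get $f[\phi]\ge f[u]=m^\theta$ at $z_0$.

Suppose now that $m(z_0)=0$ and, by contradiction, that $f[\phi](z_0)<0$. We modify the normal slope of $\phi$, as in the reduction of test functions in [IM]. There is $s_1\ge0$ such that, at $z_0$,

$$H(z_0,D\phi+sDd)-\phi_t<0\quad\text{for all }s\in[0,s_1],$$

and, if $z_0$ is a boundary point,

$$H_p(z_0,D\phi+s_1Dd)\cdot\nu<0 .$$

Indeed, if $s_1=0$ does not work, take $s_1$ slightly beyond the minimum point of the uniformly convex function $s\mapsto H(z_0,D\phi-s\nu)$. Both inequalities hold uniformly on a small neighborhood of $z_0$.

Let $\tilde\phi=\phi+s_1\alpha\zeta(d/\alpha)$. For a fixed small $\alpha$ and all large $j$, the function $u_j-\tilde\phi$ has a local minimum in that neighborhood. If the minimum point were on the boundary, we would have $Du_j=D\tilde\phi-s\nu$ with $s\ge0$, and so $V_j\cdot\nu<0$. Hence the point is interior, and there

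$$0=\mathcal E[u_j]\le\mathcal E[\tilde\phi]\le C_\alpha-\frac1{C\varepsilon_j}.$$

This is impossible for $j$ large.

*Step 2: the final condition.* Given $\alpha>0$, take an upper function $h$ with $G+\alpha\le h\le G+2\alpha$, and a lower function $\underline h$ with $G-2\alpha\le\underline h\le G-\alpha$. By (2.6) and Lemma 2.1, for $j>1/\alpha$,

$$\underline h-B(T^2-t^2)\le u_j\le h+B(e^{\kappa T}-e^{\kappa t}),$$

where $\kappa$ and then $B$ are large and independent of $j$. Hence $u(t)\to G$ uniformly.

*Step 3: formula (4.1).* Apply (R) on $[t,t_2]$ and let $t_2\to T$. Testing with a fixed curve gives the inequality $\le$ in (4.1). Conversely, the minimizers, extended as constants after $t_2$, are bounded in $H^1$. Consider a weak limit. We use lower semicontinuity on $[t,s]$ for each $s<T$, the lower bound on the running cost, and Step 2. They show that the cost of the limit is at most $u(t,x)$. ∎

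### 4.4 The continuity equation

**Proposition 4.2.** *Property (iv) holds. Moreover, for every compact interval $I\subset(0,T)$,*

$$\iint_Qm\big(|V|^2+m^\theta\big)<\infty,\qquad \iint_{Q_m\cap\{t\in I\}}m\,|D^2u|^2<\infty. \tag{4.3}$$

*Proof. Step 1: the equation.* The fields $V_j$ are locally bounded in $Q$ and converge locally uniformly in $Q_m$. So $m_jV_j\to mV$ locally uniformly in $Q$, and we can pass to the limit in (4.2). In particular, $\int m(t)$ is constant. Taking $\phi=u_j$ in (4.2) and using (3.2), we obtain

$$\int_{t_1}^{t_2}\!\!\int m(\ell+m^\theta)=\int(mu)(t_1)-\int(mu)(t_2).$$

Since $u$ is bounded, (2.1) gives the first bound in (4.3).

*Step 2: the initial condition.* Let $\phi\in\mathcal K$ be smooth and let $s\in(0,1)$. By Lemma 4.1,

$$\liminf_{j\to\infty}\big[\mathcal J((1-s)u_j+s\phi)-\mathcal J(u_j)\big]\ge0 .$$

Fix $\alpha\in(0,T/2)$. By convexity, and since $\Phi\ge0$, the times outside $[\alpha,T-\alpha]$ contribute at most $C_\phi\alpha s$ to the difference of the double integrals. On $[\alpha,T-\alpha]$ the gradients are bounded, so the first order expansion in $s$ is uniform in $j$. On that interval we also have $\Phi'(f_j)-m_j\to0$ uniformly.

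We use (4.2), let $j\to\infty$, divide by $s$, and let $s\to0$. The result is

$$\int(m\phi)(\alpha)-\int(m\phi)(T-\alpha)-\int m_0\,\phi(0)\ge-C-C_\phi\alpha,$$

where $C$ does not depend on $\phi$ or $\alpha$. Choose $\phi=\min G+k\phi_1$, where $k\in\mathbb R$ and $\phi_1$ is smooth and vanishes near $t=T$. Then

$$\liminf_{\alpha\to0}\ k\Big(\int(m\phi_1)(\alpha)-\int m_0\,\phi_1(0)\Big)\ge-C,$$

with $C$ independent of $k$. Letting $k\to\pm\infty$ shows that $m(\alpha)\to m_0$ narrowly.

*Step 3: the second bound in (4.3).* The inequalities (3.13) pass to the limit on $Q_m$, with $f=m^\theta$. There, the time component of $\mathbf A\nabla f$ is $m\operatorname{div}V$. We test with $\Theta\phi^2$, where $\phi\in C_c^\infty(0,T)$ and $\Theta=\min\{1,(f/\alpha-1)_+\}$. The term containing $\nabla\Theta$ has a favorable sign. Dropping it, we get

$$\iint\Theta\phi^2m|D^2u|^2\le C+C\iint\Theta|\phi\phi'|\,m\big(1+|D^2u|\big),$$

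with $C$ independent of $\alpha$. We conclude by Young's inequality, letting $\alpha\to0$. ∎

### 4.5 Optimal trajectories and uniqueness

**Lemma 4.2.** *There is exactly one probability measure $\eta$ on $\Gamma$ which has marginals $m(t)\,dx$ and is concentrated on solutions of $\dot\gamma=-V(t,\gamma)$. It satisfies (v).*

*Proof.* Existence follows from (S) and (4.3). Let $\eta$ be any such measure. For $\eta$-a.e. $\gamma$, we have $m(t,\gamma(t))>0$ for a.e. $t$. By (4.3), the function $t\mapsto\operatorname{div}V(t,\gamma(t))$ is also locally integrable in $(0,T)$.

On each component of the open set $\{t:m(t,\gamma(t))>0\}$ we have

$$\frac d{dt}\log m(t,\gamma(t))=\operatorname{div}V(t,\gamma(t)).$$

So no component has an endpoint in $(0,T)$, and the graph of $\gamma$ stays in $Q_m$.

On $Q_m$ the field $V$ is smooth and tangent to the boundary. Thus $\gamma$ is determined by $\gamma(T/2)$, which proves that $\eta$ is unique. Moreover, $\gamma$ lies in $\partial\Omega$ either for all $t\in(0,T)$ or for none. The first alternative has probability zero, because $m(T/2)\,dx$ gives no mass to $\partial\Omega$. ∎

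*Proof of Theorem 4.1.* It remains to show that this measure $\eta$ is the unique equilibrium. By Proposition 4.2, $e_0\sharp\eta=m_0\,dx$ and $\int J_m\,d\eta<\infty$.

Along $\eta$-a.e. $\gamma$ we have

$$\frac d{dt}u(t,\gamma)=-L(t,\gamma,\dot\gamma)-m(t,\gamma)^\theta .$$

So the cost of $\gamma$ on $[t,T]$ equals $u(t,\gamma(t))$. Let $\tilde\gamma\in\Gamma$ have the same initial point. By (4.1), its cost on $[t,T]$ is at least $u(t,\tilde\gamma(t))$. Both curves are in $H^1$, so $|\gamma(t)-\tilde\gamma(t)|=o(\sqrt t)$. By (i), $u(t,\cdot)$ is Lipschitz with constant $C/\sqrt t$ for small $t$. Therefore

$$u(t,\gamma(t))-u(t,\tilde\gamma(t))\to0\qquad\text{as }t\to0,$$

and $J_m[\gamma]\le J_m[\tilde\gamma]$. Hence $\eta$ is an equilibrium.

For uniqueness we use the monotonicity argument of [LL]. Let $\eta'$ be another equilibrium, with density $m'$. Both densities belong to $L^{1+\theta}$. Coupling $\eta$ and $\eta'$ through their initial points, we get

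$$\int J_m\,d\eta\le\int J_m\,d\eta',\qquad \int J_{m'}\,d\eta'\le\int J_{m'}\,d\eta .$$

Adding these inequalities gives $\iint(m^\theta-(m')^\theta)(m-m')\le0$. So $m'=m$ a.e., and both inequalities are equalities. Consequently, $\eta'$-a.e. $\gamma$ is optimal for $J_m$, and its cost on $[t,T]$ is $u(t,\gamma(t))$.

For a.e. $t$, the point $(t,\gamma(t))$ belongs to $Q_m$, and differentiation gives

$$H(t,\gamma,Du)+Du\cdot\dot\gamma+L(t,\gamma,\dot\gamma)=0 .$$

This means that $\dot\gamma=-V(t,\gamma)$. By narrow continuity, $\eta'$ has marginals $m(t)\,dx$ for every $t\in(0,T)$. Lemma 4.2 now gives $\eta'=\eta$. ∎

## 5 Appendix: proof of Proposition 3.1

To avoid the corners of $[0,T]\times\overline\Omega$, we solve a penalized problem on the circle $\mathbb T=\mathbb R/(T+4)\mathbb Z$. We make $H$ periodic by composing its time variable with a smooth periodic function equal to $t$ on $[0,T]$. By approximation, we may assume that $g_0$ and $g_T$ are smooth.

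Take $g\in C^\infty(\mathbb T\times\overline\Omega)$ with $|g|\le A_0$, equal to $g_0$ for $t\in[-1,0]$ and to $g_T$ for $t\in[T,T+1]$. Take $a\in C^\infty(\mathbb T)$, nonnegative and vanishing exactly on $[0,T]$. We consider (2.4) on $\mathbb T\times\overline\Omega$ with

$$r=k\,a(t)(g-u),$$

where $k$ is large, depending on $\varepsilon$.

*Step 1: a uniform bound.* For $C$ large, $h=-Cd$ is an upper function and $-h$ is a lower function. For $t\in[-1,T+1]$, set

$$v^+=h+B\big(1+e^{\kappa(T+1)}-e^{\kappa t}\big),\qquad v^-=-h+B\big((t+1)^2-(T+3)^2\big).$$

By (2.6), we can choose $\kappa$ and then $B$, independently of $\varepsilon$, so that $\pm\mathcal E[v^\pm]>0$ and $\pm v^\pm\ge A_0+2$ on this interval. We extend the time-dependent parts smoothly to $\mathbb T$, keeping $\pm v^\pm\ge A_0+1$.

Outside $[-1,T+1]$ the function $a$ is bounded away from zero. So, for $k$ large, $v^+$ is a strict supersolution and $v^-$ a strict subsolution on the whole circle. By Lemma 2.1, every solution satisfies $v^-\le u\le v^+$. Thus $|u|\le A$, with $A$ independent of $\varepsilon$ and $k$.

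*Step 2: existence.* We apply the method of continuity to

$$H_s=sH+(1-s)|p|^2/2,\qquad g_s=sg,\qquad s\in[0,1].$$

For $s=0$, the function $u=0$ is a solution. Step 1 is uniform in $s$. For $\varepsilon\le\varepsilon_0$, Theorem 3.1 on the intervals $[t-1,t+1]$ gives a $C^1$ bound, depending on $\varepsilon$, $k$ and $g$ but not on $s$. Then (E) gives bounds on all derivatives. Hence the set of parameters $s$ for which a smooth solution exists is closed.

The linearized problem is an oblique derivative problem, Fredholm of index zero in Hölder spaces. Its zero order coefficient $ka$ is nonnegative and not identically zero. By the strong maximum principle and Hopf's lemma, its kernel is trivial. The implicit function theorem and Schauder regularity show that the set of parameters is also open. So there is a smooth solution for $s=1$.

*Step 3: the values at $0$ and $T$.* Take an upper function $h$ with $g_0+\delta\le h\le g_0+2\delta$. For fixed $\varepsilon$, (2.6) gives

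$$\big|\mathcal E[h+y]+y''\big|\le C_1\big(1+(y')^2\big).$$

Choose $\kappa>\max\{2C_1,1/\delta,1/T,1\}$ and set $\alpha=1/(3\kappa)$. For $\alpha'\in(0,\alpha)$, define

$$y(t)=\kappa^{-1}\log(2+t/\alpha')\qquad\text{on }[-\alpha',\alpha].$$

On this interval $y\ge0$, $y'\ge1$ and $-y''=\kappa(y')^2$, so $\mathcal E[h+y]>0$. Take $\alpha'$ so small that $y(\alpha)\ge A+A_0$. Extend $y$ smoothly to $[-1,\alpha]$, with $y>-\delta/2$ and $y(-1)\ge A+A_0$.

On $[-1,0]$ we have $h+y-g\ge\delta/2$, and on $[-1,-\alpha']$ the function $a$ is bounded away from zero. Hence, for $k$ large, $h+y$ is a strict supersolution on $[-1,\alpha]$. It dominates $u$ at both ends, so Lemma 2.1 gives

$$u(0)\le h+y(0)\le g_0+3\delta .$$

The lower bound is obtained in the same way, with a lower function and $-y$. The two bounds at time $T$ are obtained with $\pm y(T-t)$. Since $r=0$ on $[0,T]$ and $\delta$ is arbitrary, the restriction of $u$ to $[0,T]\times\overline\Omega$ has the required properties. ∎
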